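\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Lo}{\mathsf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
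\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title[Morita equivalence for Leavitt path algebras]{Morita equivalence for Leavitt path algebras in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Irreducible shifts of finite type are classified up to flow equivalence by a group and a determinant. The associated $C^*$-algebras do not see the sign of the determinant, and the Algebraic Kirchberg--Phillips Question asks whether the same is true of Leavitt path algebras. We answer this question in the negative over every field of characteristic zero. Over such a field, purely infinite simple Leavitt path algebras of finite graphs are Morita equivalent exactly when the graphs are flow equivalent, and they are classified up to isomorphism by the pointed Grothendieck group and the determinant. In particular the Leavitt algebra $L_2$ is not isomorphic to its Cuntz splice. The proof expresses the sign through Cartan determinants of finite-dimensional algebras, which we compute using $2$-adic topological Hochschild homology.
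\end{abstract}

\maketitle

\section{Introduction}

Let $E$ and $F$ be finite graphs, with adjacency matrices $A_E$ and $A_F$, whose Leavitt path algebras $L_k(E)$ and $L_k(F)$ over a field $k$ are purely infinite simple. The group $K_0(L_k(E))$ is the cokernel of $I-A_E^t$. In 1984 Franks \cite{Franks} proved a theorem which, in this language, says that two conditions are equivalent.

\smallskip
\noindent{\bf The Flow Classification Theorem}:
\begin{itemize}
\item[(F1)] The edge shifts of $E$ and $F$ are flow equivalent.
\item[(F2)] $K_0(L_k(E))\cong K_0(L_k(F))$ and $\det(I-A_E)=\det(I-A_F)$.
\end{itemize}

\noindent
The group determines the determinant up to sign. R\o rdam \cite{Rordam} showed that the sign plays no part in the classification of the corresponding $C^*$-algebras. Abrams, Louly, Pardo and Smith \cite{ALPS} showed that (F2) implies Morita equivalence of the Leavitt path algebras, and that it implies isomorphism if the classes of the units correspond. Whether the determinant can be omitted from their hypotheses is the \emph{Algebraic Kirchberg--Phillips Question}; see \cite{AAS,CH}. Its best known instance asks whether the Leavitt algebra $L_2$ is isomorphic to its Cuntz splice $L_{2-}$.

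We prove that in characteristic zero the determinant cannot be omitted. This completes both classifications.

\smallskip
\noindent{\bf The Morita Classification Theorem} (Theorem \ref{morita}). If $k$ has characteristic zero, then (F1) and (F2) are equivalent to each of the following.
\begin{itemize}
\item[(F3)] The rings $L_k(E)$ and $L_k(F)$ are Morita equivalent.
\item[(F4)] The rings ${\rm M}_\infty(L_k(E))$ and ${\rm M}_\infty(L_k(F))$ are isomorphic.
\end{itemize}

\noindent{\bf The Isomorphism Classification Theorem} (Theorem \ref{iso}). If $k$ has characteristic zero, then the following are equivalent.
\begin{itemize}
\item[(I1)] The rings $L_k(E)$ and $L_k(F)$ are isomorphic.
\item[(I2)] $(K_0(L_k(E)),[1])\cong(K_0(L_k(F)),[1])$ and $\det(I-A_E)=\det(I-A_F)$.
\end{itemize}

\noindent
No grading, involution or diagonal subalgebra is assumed to be preserved. The invariance of the determinant does not need simplicity either: for $k$-linear equivalences it holds for all finite graphs without sinks (Theorem \ref{invariance}).

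The proof has two parts. Write $C_B$ for the Cartan matrix of a finite-dimensional algebra $B$. In Section 2 we construct, from a Morita equivalence, finite-dimensional algebras $B$ and $B'$ of finite global dimension with
\[
\det(I-A_E)\det C_B=\det(I-A_F)\det C_{B'}.
\]
Eilenberg \cite{Eilenberg} showed that such Cartan determinants are $\pm1$, and the Cartan determinant conjecture predicts that they are $1$. In Sections 3 and 4 we prove this over algebraically closed fields of characteristic zero.

Some comments on context and method follow.

First, earlier results that detect the sign use more structure than the ring. Johansen and S\o rensen \cite{JS} proved that $L_2$ and $L_{2-}$ are not $*$-isomorphic over $\ZZ$. Bilich and Dor-On \cite{BD} proved, using the graded Morita theorem of Abrams, Ruiz and Tomforde \cite{ART}, that graded Morita equivalence of Leavitt path algebras of finite essential graphs is strong shift equivalence. Our result is the ungraded counterpart of theirs. In the other direction, Corti\~nas and Montero \cite{CM} showed that polynomial homotopy equivalence does not see the sign.

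Second, published cases of the Cartan determinant conjecture include global dimension two \cite{Zacharia}, positively graded algebras \cite{Wilson} and representation-finite algebras \cite{Enomoto,CG}. See \cite{LSZ} for a recent account. The algebras of Section 2 have no evident grading, and we have no bound on their global dimension, so we need the general statement.

Third, we use several ideas of others. The chain of modules in Section 2 is Iyama's \cite{Iyama}, and Lemma \ref{gldim} follows Ringel's treatment of it \cite{Ringel}. The category $\cT$ of Section 3 is a form of Ocneanu's tube category, and the map $\sigma$ is modelled on the shearing formula of Ben-Zvi and Nadler \cite{BN}. Its target is a version of the logarithmic topological Hochschild homology of Hesselholt and Madsen \cite{HM}, built as in Dundas and McCarthy \cite{DM}. Denominators are removed by a theorem of Bhatt, Clausen and Mathew \cite{BCM}, in the form given by Land, Mathew, Meier and Tamme \cite{LMMT}.

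Finally, we do not settle the question in positive characteristic. Section 2 is valid there, but Sections 3 and 4 need an embedding of the field of definition in a $2$-adic field.

\section{The Reduction Theorem}

This section is ring-theoretic, and its goal is the following result.

\begin{theorem}[The Reduction Theorem]\label{reduction}
Let $k$ be an algebraically closed field, and let $E$ and $F$ be finite graphs without sinks. If $L_k(E)$ and $L_k(F)$ are Morita equivalent as $k$-algebras, then there are finite-dimensional $k$-algebras $B$ and $B'$ of finite global dimension such that
$\det(I-A_E)\det C_B=\det(I-A_F)\det C_{B'}$.
\end{theorem}

We first show that the Morita context restricts to the two path algebras, up to finite-dimensional errors. We then enlarge the restricted context to a ring on which an Euler form is defined, and compute the discriminant of that form in two ways.

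Put $L=L_k(E)$. Our conventions are $s(f)f=f=fr(f)$, $f^*g=\delta_{f,g}r(f)$ and $v=\sum_{s(f)=v}ff^*$. Let $P\subseteq L$ be the path algebra, which is hereditary, and let $\fm$ be its arrow ideal. Put $Q=P^*$ and $\fn=\fm^*$. Products of subspaces denote linear spans. For $a\in L$ and all large $n$,
\begin{equation}\label{torsion}
a\fm^n\subseteq P,\qquad \fn^na\subseteq Q,\qquad \fm^nL=L.
\end{equation}
Primes denote the same objects for $F$.

A \emph{lattice} in a right $L$-module is a finitely generated $P$-submodule $U$ that generates it over $L$. By \eqref{torsion}, every element of the module is carried into $U$ by a power of $\fm$. Also $U\fm^n$ is a lattice of finite codimension in $U$. Hence any finitely generated $P$-submodule is finite-dimensional modulo $U$.

If the two isomorphic $K_0$-groups are infinite, both determinants vanish and there is nothing to prove. Otherwise both are nonzero. Then every cycle has an exit, so from each vertex there are two distinct paths of the same length. We assume this from now on.

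Fix a Morita context and work in its Morita ring
\[
R=\begin{pmatrix}L&Y\\X&L'\end{pmatrix},\qquad e=1_L,\quad e'=1_{L'}.
\]
Choose finite-dimensional subspaces $Z\subseteq X$ and $Z'\subseteq Y$ with $e\in Z'Z$ and $e'\in ZZ'$.

\begin{lemma}\label{transverse}
If $Z_0\subseteq X$ is finite-dimensional, then so is $Q'Z_0\cap Z_0P$.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $E$ and $w$ a vertex of $F$. We need two facts.

(a) Left multiplication by a nonzero $p\in Pv$ is injective on $vL$. Indeed, if $0\ne a\in vL$, then $0\neq a\lambda\in vP$ for some path $\lambda$. Comparing terms of top degree gives $pa\lambda\ne0$.

(b) If $q_1,q_2\in wQ'$ are nonzero, then $q_1L'\cap q_2L'\ne0$. To see this, let $\mu$ be a shortest path such that $\mu^*$ occurs in $q_i$. For every long enough path $\lambda$ starting at $w$, the element $q_i\mu\lambda$ is a nonzero multiple of $\lambda$ plus a combination of shorter paths. So $q_iL'$ contains a subspace of finite codimension in the infinite-dimensional space $wP'$.

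We may assume that $Z_0$ is stable under multiplication by vertices. It then suffices to show that each $D=wQ'Z_0\cap Z_0Pv$ is finite-dimensional. Let $\mu\ne\nu$ be paths of the same length starting at $v$. By \eqref{torsion}, the conditions
\[
Z'd\subseteq P,\qquad d\mu Z'\subseteq Q',\qquad d\nu Z'\subseteq Q'
\]
hold on a subspace of finite codimension in $D$. Suppose that they hold for some $d\neq0$. Since $Z'd\ne0$, fact (a) shows that left multiplication by $d$ is injective on $vL$, and therefore on $vY$. So there are nonzero $q_1\in d\mu Z'$ and $q_2\in d\nu Z'$. Since $\mu Y\cap\nu Y=0$, we get $q_1L'\cap q_2L'=0$. This contradicts (b).
\end{proof}

\begin{lemma}\label{context}
There are sub-bimodules ${}_{P'}M_P\subseteq X$ and ${}_PN_{P'}\subseteq Y$ that are projective lattices as right modules and satisfy $NM\subseteq\fm$ and $MN\subseteq\fm'$.
\end{lemma}

\begin{proof}
Let $U=ZP$. Choose a finite-dimensional $Z_0\supseteq Z$ with $f^*U\subseteq U+Z_0$ for every edge $f$ of $F$. Put $V=Q'Z_0$ and $Z_1=Z_0+(U\cap V)$. Then $Z_1$ is finite-dimensional by Lemma \ref{transverse}.

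We claim that $U\subseteq P'Z_1$. For $u\in U$ there is an $n$ with $(\fn')^nu\subseteq V$, and we induct on $n$. If $n=0$, then $u\in Z_1$. Otherwise write $f^*u=u_f+z_f$ with $u_f\in U$ and $z_f\in Z_0$. Then $(\fn')^{n-1}u_f\subseteq V$, so $u=\sum_ff(u_f+z_f)\in P'Z_1$.

By symmetry $Z'P'\subseteq PZ_1'$ for a finite-dimensional $Z_1'\subseteq Y$. For large $c$ put
\[
M=P'Z\fm^c,\qquad N=PZ'(\fm')^c.
\]
Then $Z'M\subseteq PZ_1'Z\fm^c\subseteq\fm$. Multiplication by a basis of $Z'$ therefore embeds $M$ in a free $P$-module, and $M$ is projective. Moreover $Z\fm^c\subseteq M\subseteq ZZ'M\subseteq ZP$, so $M$ is a lattice. In the same way $N$ is a projective lattice inside $Z'P'$. Thus $NM\subseteq Z'M\subseteq\fm$, and likewise $MN\subseteq\fm'$.
\end{proof}

Let $\Lambda=\left(\begin{smallmatrix}P&N\\M&P'\end{smallmatrix}\right)\subseteq R$. Right multiplication by $M$ or $N$ takes lattices to lattices. In particular, for large $n$,
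\begin{equation}\label{cofinal}
\fm^n\subseteq NM\subseteq\fm,\qquad(\fm')^n\subseteq MN\subseteq\fm'.
\end{equation}

If $V\subseteq Re$ is a projective $P$-submodule, then
\begin{equation}\label{inj}
V\otimes_Pe\Lambda\longrightarrow R\quad\text{is injective.}
\end{equation}
Indeed, an element $\xi$ of the kernel of $V\otimes_PL\to Re$ satisfies $\xi\fm^n\subseteq V\otimes1$ for large $n$. So $\xi\fm^n=0$, and $\xi=0$. Now tensor over $L$ with $eR$, and note that $V\otimes_Pe\Lambda$ embeds in $V\otimes_PeR$ because $V$ is flat. The same holds for $e'$.

Let $U$ be a right ideal of $\Lambda$ that contains $\Lambda e\Lambda$. Then $Ue$ and $Ue'$ are projective lattices, and $U/Ue\Lambda$ and $U/Ue'\Lambda$ are finite-dimensional. Write $\bar U=U/Ue\Lambda=U/\Lambda e\Lambda$. Let $\cC$ be the category of these modules $\bar U$, whose morphisms are the maps \emph{induced by} $\Lambda$-homomorphisms between the right ideals. Adjoin direct sums and images of idempotents, so that $\cC$ is a Krull--Schmidt category. Define
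\[
U_0=\Lambda,\qquad\bar U_{j+1}=\operatorname{rad}(\End_\cC\bar U_j)\cdot\bar U_j .
\]
The dimensions decrease until $\bar U_t=0$. Put
\[
U=U_0\oplus\dots\oplus U_t,\quad\Gamma=\End_\Lambda(U),\quad B=\Gamma/\Gamma e\Gamma,\quad B'=\Gamma/\Gamma e'\Gamma,
\]
where $\Lambda=\End_\Lambda(U_0)$ is viewed as a corner of $\Gamma$.

The right $P$-module $\Gamma e=Ue$ is finitely generated projective, so \eqref{inj} gives
\[
\Gamma e\otimes_Pe\Gamma\cong\Hom_\Lambda(U,Ue\Lambda)=\Gamma e\Gamma.
\]
Thus the idempotent ideal $\Gamma e\Gamma$ is finitely generated projective as a right module. It follows that $\operatorname{Ext}^i_\Gamma(B,V)=0$ for $i>0$ and every $B$-module $V$, so $\operatorname{Ext}_B$ and $\operatorname{Ext}_\Gamma$ agree on $B$-modules. Also $B$ embeds in $\End_k(U/Ue\Lambda)$, so it is finite-dimensional. All of this holds for $e'$ and $B'$ as well.

\begin{lemma}\label{gldim}
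The algebra $B=\End_\cC(\bar U)$ has finite global dimension.
\end{lemma}

\begin{proof}
The \emph{level} of an indecomposable summand $H$ of $\bar U$ is the largest $j$ such that $H$ is isomorphic in $\cC$ to a summand of $\bar U_j$. View $H$ as such a summand, and put $H'=H\cap\bar U_{j+1}$. Endomorphisms of $\bar U_j$ restrict to $\bar U_{j+1}$, so $H'$ is a summand of $\bar U_{j+1}$. A morphism to $H$ with image in $H'$ factors through $H'$ in $\cC$.

Let $f\colon H_1\to H$ be a non-isomorphism, with $H_1$ indecomposable of level at least $j$. By construction $H_1$ is the sum of the images of the morphisms $h\colon\bar U_j\to H_1$. Each $fh$ lies in the radical of $\End_\cC\bar U_j$, so $f(H_1)\subseteq H'$.

Now consider $\Hom_\cC(\bar U,H)/\Hom_\cC(\bar U,H')$, which has projective dimension at most one. We have shown that its composition factors are the simple module at $H$, once, and simple modules of lower level. Induction on the level finishes the proof.
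\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Let $\cN$ be the category of finite-dimensional right $\Gamma$-modules $V$ such that $Ve$ is killed by a power of $\fm$. By \eqref{cofinal} and the identity $(MN)^{n+1}=M(NM)^nN$, this is the same as asking that $Ve'$ be killed by a power of $\fm'$.

For a vertex $v$ of $E$, the map $v\fm\otimes_Pe\Lambda\to v\Lambda$ is injective by \eqref{inj}. Its cokernel is finite-dimensional, because $\fm N$ is a lattice. Since $U$ is finitely generated, applying $\Hom_\Lambda(U,-)$ gives an exact sequence
\[
0\to\bigoplus_{s(f)=v}r(f)\Gamma\to v\Gamma\to\Delta_v\to0
\]
with $\Delta_v$ finite-dimensional and $\Delta_ve=vP/v\fm$.

A simple $\Gamma$-module $V$ with $Ve\neq0$ is determined by the simple $P$-module $Ve$. So the simple objects of $\cN$ are the simple $B$-modules together with one module for each $v$. The latter occurs once in $\Delta_v$, and the other composition factors of $\Delta_v$ are $B$-modules. This has two consequences. The $\Delta_v$ and the simple $B$-modules form a basis of $K_0(\cN)$. And, by Lemma \ref{gldim}, every object of $\cN$ has a finite resolution by finitely generated projective $\Gamma$-modules. The simple $B'$-modules belong to $\cN$, so $B'$ has finite global dimension.

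Consider the form $\chi=\sum_i(-1)^i\dim\operatorname{Ext}^i_\Gamma$ on $K_0(\cN)$. We have $\chi(\Delta_v,\Delta_w)=(I-A_E)_{vw}$, and $\chi(\Delta_v,V)=0$ for every $B$-module $V$. On the simple $B$-modules the matrix of $\chi$ is $C_B^{-1}$, up to transposition. Hence the determinant of $\chi$ in any $\ZZ$-basis is $\det(I-A_E)/\det C_B$. The same computation with $e'$ gives $\det(I-A_F)/\det C_{B'}$. Both Cartan determinants are $\pm1$, and the theorem follows.
\end{proof}

\section{The Shearing Theorem}

In this section $k$ is a finite extension of $\QQ_2$, with ring of integers $\cO$ and residue field $\FF$. We compare two ways in which an invertible virtual bimodule acts on Hochschild homology.

An \emph{algebra} will mean a finite-dimensional $k$-algebra $A$ of finite global dimension such that $A/\operatorname{rad}A$ is a product of copies of $k$. Modules are finite-dimensional. Every $A$-$A'$-bimodule has a finite resolution by sums of bimodules $Ae\otimes_kfA'$, with $e$ and $f$ idempotent. We write tensor products of composable bimodules by juxtaposition, and put $\tr G=G/[A,G]$ for an $A$-bimodule $G$. There are canonical isomorphisms $\tr{GG'}\cong\tr{G'G}$. If $G$ is right projective, $G^*$ denotes its dual as a right module. The next lemma is a form of the Mukai pairing.

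\begin{lemma}\label{mukai}
The functor $\tr-$ is exact on right projective $A$-bimodules, and on left projective ones. For right projective $G$, the formula
\[
(g,\phi)\longmapsto\operatorname{Tr}_k\bigl(A\ni x\mapsto\phi(xg)\bigr)
\]
defines a perfect pairing $\tr G\times\tr{G^*}\to k$. For $G=G_0\cdots G_m$, with all factors right projective, the pairing is invariant under cyclic permutation.
\end{lemma}

\begin{proof}
Cyclicity of $\operatorname{Tr}_k$ shows that the pairing is well defined. On pure tensors it is the trace of the composite of the maps $x\mapsto\phi_i(xg_i)$, which gives the last assertion.

If $G=Ae\otimes fA$, then $G^*=Af\otimes\Hom_k(Ae,k)$. The Hochschild homologies of $G$ and $G^*$ are then $fAe$ and its dual, both in degree zero, and the pairing is evaluation. In general take a finite projective bimodule resolution of $G$. It splits on the right, so its dual is a coresolution of $G^*$. Hence $HH_i(A,G^*)$ is dual to $HH_{-i}(A,G)$ for every $i\in\ZZ$. Both therefore vanish for $i\ne0$, and the pairing is perfect for $i=0$. The left projective case is symmetric.
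\end{proof}

We use the following standard facts. Multi-exact functors induce maps on smash products of $K$-theory spectra, coherently (see \cite{GH}). All such functors below are built from tensor products, and their coherence isomorphisms are the canonical ones. For a spectral category $\cC$, let $K(\cC)$ be the $K$-theory of its perfect modules. An object of $\cC$ gives a point of $K(\cC)$, and an isomorphism in $\pi_0\cC$ gives a homotopy class of paths. The trace $K(\cC)\to\THH(\cC)^{hS^1}$ sends an object to the cyclic point formed by its identity morphisms. We write $\TC^-=\THH^{hS^1}$.

Let $\mathbb B(A,A')$ be the exact category of $A$-$A'$-bimodules that are projective on each side. Let $\cK$ be the spectral category of algebras with $\cK(A,A')=K(\mathbb B(A,A'))$. By Lemma \ref{mukai}, the functors $(G_0,\dots,G_m)\mapsto\tr{G_0\cdots G_m}$ define an $S^1$-map $\THH(\cK)\to K(k)$, with trivial action on the target. Composing with the trace gives
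\[
\tau\colon K(\cK)\to K(k)^{BS^1}.
\]
This sends $A$ to the constant map at $\tr A$. We always map $K(k)$ into $K(k)^{BS^1}$ as the constants.

\begin{definition}
Let $g\colon A\to A'$ be an isomorphism in $\pi_0\cK$. Applying $\tau$ gives a path $\mu(g)$ from $\tr A$ to $\tr{A'}$. The Hattori--Stallings trace of left multiplication gives a linear isomorphism $\rho(g)\colon\tr A\to\tr{A'}$, and so a second path with the same ends. We put
\[
\theta(g)=\mu(g)-\rho(g)\in\pi_1\bigl(K(k)^{BS^1}\bigr).
\]
\end{definition}

Let $\Lo$ denote $K(1)$-localization at the prime $2$. It kills all $K(\FF)$-modules, since $K(\FF)^\wedge_2=H\ZZ_2$. Using the localization sequence, and then the homotopy fixed points of the $S^1$-equivariant trace $K(\cO)\to\THH(\cO)$, we get
\[
\Phi\colon K(k)^{BS^1}\to\Lo\bigl(K(k)^{BS^1}\bigr)\simeq\Lo\bigl(K(\cO)^{BS^1}\bigr)\to\bT:=\Lo\TC^-(\cO).
\]

\begin{theorem}[The Shearing Theorem]\label{shear}
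$\Phi(\theta(g))=0$ for every isomorphism $g$ in $\pi_0\cK$.
\end{theorem}

Here is the plan. We extend $\Phi\tau$ to a larger category $\cT$, whose mapping spectra are $H\ZZ$-modules. After truncating and inverting $2$, this category becomes the category of vector spaces, so the extension is homotopic to $\Phi\rho$. The remaining work is to show that this homotopy is constant at each object. We begin with a convenient model for $\bT$.

For a functor $X$ from finite pointed sets to spectra, let $\partial X$ be its linearization. That is, $\partial$ is the colimit-preserving functor that sends $\Sigma^\infty_+\operatorname{Map}_*(T,-)$ to the dual of $\Sigma^\infty T$. It is symmetric monoidal for Day convolution (compare \cite{Lydakis}), it kills constant functors, and there is a monoidal transformation $X(S^0)\to\partial X$. If $X(T)=\Sigma_+^\infty(M\otimes\tilde\ZZ[T])$ for an abelian group $M$, then $\partial X=HM$. If $X$ is connective, then so is $\partial X$, and
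\begin{equation}\label{pizero}
\pi_0\partial X=\operatorname{coker}\bigl(\mathrm{pr}_1+\mathrm{pr}_2-\nabla\colon\pi_0X(S^0\vee S^0)\to\pi_0X(S^0)\bigr).
\end{equation}

The cyclic lists $\underline T=(T_0,\dots,T_m)$ of finite pointed sets form a category, the Grothendieck construction on the cyclic nerve for the smash product. Given a functor $X$ from this category to spectra, take its left Kan extension along $\underline T\mapsto([m],T_0\wedge\dots\wedge T_m)$ and apply $\partial$. The result is a cyclic spectrum, whose realization we denote by $\|X\|$.

For an exact category $\cV$, let $\Rep_{\underline T}(\cV)$ be the exact category of diagrams
\[
u_{i,t}\colon V_i\to V_{i+1}\qquad(i\in\ZZ/(m+1),\ t\in T_i\smallsetminus\{*\}).
\]
This is functorial in $\underline T$. Maps of pointed sets add arrows along their fibres, faces compose arrows, and degeneracies insert an identity. Put $\cY(\cV)=\|K\Rep(\cV)\|$. The diagrams with all $T_i=S^0$ and identity arrows give an $S^1$-map $c\colon K(\cV)\to\cY(\cV)$.

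Call a diagram of $k$-vector spaces \emph{bounded} if its arrows preserve some family of $\cO$-lattices, and \emph{nilpotent} if all sufficiently long composites vanish. These form Serre subcategories $\Nil\subseteq\Rep^b$. Put
\[
\cY=\|K(\Rep^b/\Nil)\|,
\]
and again write $c\colon K(k)\to\cY$ for the map given by identity arrows.

\begin{lemma}\label{target}
There is an equivalence $\Lo(\cY^{hS^1})\simeq\bT$ under which $c^{hS^1}$ induces $\Phi$.
\end{lemma}

\begin{proof}
The groupoid $\Rep_{\underline T}(\cV)^\simeq$ is the colimit, over $(V_i)\in(\cV^\simeq)^{m+1}$, of the sets $\prod_i\Hom(V_i,V_{i+1})\otimes\tilde\ZZ[T_i]$. So $\|\Sigma^\infty_+\Rep(\cV)^\simeq\|$ is the cyclic bar construction $\THH(\cV)$ of the additive category $\cV$. The $S_\bullet$-construction commutes with $\Rep$, and $\|-\|$ commutes with colimits. Hence
\[
\cY(\cV)=\colim_n\Sigma^{-n}|\THH(S^{(n)}_\bullet\cV)|.
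\]
This is the Dundas--McCarthy $\THH$ of an exact category, and $c$ is their trace. For split exact $\cV$, the map $\THH(\cV)\to\cY(\cV)$ is an equivalence \cite{DM}. In that case $c$ agrees with the trace of the spectral category $\cV$, compatibly with the evident identification on objects. Indeed, that identification is natural in $\cV$, and the target preserves finite products. So it is an identification of $E_\infty$-maps, and it extends to the group completion.

By d\'evissage $K(\Nil_{\underline T})=K(k)^{m+1}$. This is constant in the $T_i$, so $\cY=\|K\Rep^b\|$. Next, $\Rep^b$ is the quotient of the category of diagrams of finitely generated $\cO$-modules by the torsion diagrams. Every such diagram is a quotient of a diagram of free modules, since the arrows can be lifted. Localization, d\'evissage and resolution give a cofibre sequence
\[
\THH(\FF)\to\THH(\cO)\to\cY,
\]
whose second map commutes with $c$. Finally $\Lo\TC^-(\FF)=0$.
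\end{proof}

\begin{definition}
An object of $\cT$ is a triple $x=(A,F,F^\circ)$, where $F\in\mathbb B(A,A)$ and $F^\circ$ is an $\cO$-lattice in $F$. We often omit $F^\circ$. For two objects $x,x'$ and a finite pointed set $T$, consider the bimodules $G\in\mathbb B(A,A')$ equipped with bimodule maps
\[
\alpha_t\colon FG\to GF'\qquad(t\in T\smallsetminus\{*\}).
\]
They form an exact category, with exactness tested on $G$. Call $(G,\alpha)$ \emph{integral} if some lattice $G^\circ\subseteq G$ satisfies $\alpha_t(F^\circ G^\circ)\subseteq G^\circ F'^\circ$ for all $t$. Here a product of lattices is the $\cO$-span of the pure tensors. Let $\cE_T(x,x')$ consist of the iterated extensions of integral objects.

Tensor product gives biexact composition functors $\cE_T\times\cE_{T'}\to\cE_{T\wedge T'}$. The unit $(A,\mathrm{id})$ is integral, because some order of $A$ preserves $F^\circ$ on both sides. We obtain a spectral category with
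\[
\cT(x,x')=\partial\bigl(T\mapsto K\cE_T(x,x')\bigr).
\]
\end{definition}

There is a functor $\cK\to\cT$ given by $A\mapsto(A,A,A^\circ)$, for a chosen order $A^\circ$, and $G\mapsto(G,\mathrm{id})$. There is also a functor $\iota\colon\proj\cO\to\cT$ given by $V\mapsto(k,V\otimes k,V)$ and $(u_t)\mapsto(k,(u_t))$.

We now define the sheared trace. Given a cyclic sequence of objects $(G_i,\alpha_i)\in\cE_{T_i}(x_i,x_{i+1})$, put $V_i=\tr{F_iG_iG_{i+1}\cdots G_{i-1}}$, and let $u_{i,t}$ be the composite
\[
V_i\xrightarrow{\ \alpha_{i,t}\ }\tr{G_iF_{i+1}G_{i+1}\cdots G_{i-1}}\cong V_{i+1}.
\]
This diagram is multi-exact in the $(G_i,\alpha_i)$, by Lemma \ref{mukai}. For integral objects, the images of $F_i^\circ G_i^\circ\cdots G_{i-1}^\circ$ show that it is bounded, and so it is bounded in general. Composing two consecutive morphisms composes the corresponding arrows. Inserting a unit inserts an identity, and rotating the sequence rotates the diagram. We therefore obtain an $S^1$-map $\sigma\colon\THH(\cT)\to\cY$. With the trace and Lemma \ref{target}, it gives
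\[
\zeta\colon K(\cT)\to\bT.
\]
Three properties follow directly from the construction.
\begin{itemize}
\item[(Z1)] For each object there is a canonical identification $\zeta(A,F)=\Phi\tr F$.
\item[(Z2)] The restriction of $\zeta$ to $K(\cK)$ is $\Phi\tau$.
\item[(Z3)] The map $\zeta\iota$ is the restriction of $\Phi$ to $K(\cO)$.
\end{itemize}
On objects, the homotopies in (Z2) and (Z3) are those of (Z1).

We need two auxiliary categories, one for exact sequences and one for cyclic permutation.

\begin{definition}
An object of $\cS$ is an exact sequence $0\to F_1\to F_2\to F_3\to0$ in some $\mathbb B(A,A)$, with an arbitrary lattice in each term. Its morphism data are a bimodule $G\in\mathbb B(A,A')$ and maps of exact sequences $\alpha_t\colon F_\bullet G\to GF'_\bullet$. Let $p_1,p_2,p_3$ be the three projections to the data defining $\cT$.

An object of $\cR$ consists of an algebra $A$, a left module $X=Ae$, a projective right module $Y$, and lattices in $XY=X\otimes_kY$ and $YX=Y\otimes_AX$. Its morphism data are a bimodule $G\in\mathbb B(A,A')$, a vector space $W$, a single left linear map $a\colon XW\to GX'$, and right linear maps $b_t\colon YG\to WY'$. Let $p_1$ and $p_2$ send the object to $(A,XY)$ and $(k,YX)$, and send the morphism to $G$ and $W$ equipped with
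\[
XYG\xrightarrow{b_t}XWY'\xrightarrow{a}GX'Y',\qquad
YXW\xrightarrow{a}YGX'\xrightarrow{b_t}WY'X'.
\]

In both cases exactness is componentwise. We keep those morphism data whose images under all $p_j$ lie in $\cE_T$, and apply $\partial K$ as before. This gives spectral categories $\cS$ and $\cR$ with functors $p_j$ to $\cT$. An object of $\cT$, $\cS$ or $\cR$ is \emph{plain} if $A=k$ (and $e=1$).
\end{definition}

Let $\cC$ be one of these three categories, and put $h\cC=\pi_0\cC[1/2]$. Integer multiples of the unit give ring maps $H\ZZ\to\cC(x,x)$. So the mapping spectra are connective and $K(1)$-acyclic. For a connective $K(1)$-acyclic ring spectrum $R$, the map $\Lo K(R)\to\Lo K(\pi_0R[1/2])$ is an equivalence \cite{LMMT}. Applying this to endomorphism rings of finite sums, and passing to the colimit, gives
\begin{equation}\label{purity}
\Lo K(\cC)\simeq\Lo K(h\cC).
\end{equation}

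Any pair $(G,\alpha)$, with $T=S^0$, becomes integral when $\alpha$ is multiplied by a large power $2^r$. So it has a class $[G,\alpha]=2^{-r}[G,2^r\alpha]$ in $h\cT$. By \eqref{pizero} these classes generate, they are additive in $\alpha$, and they are additive on exact sequences.

In particular, on a direct sum an off-diagonal $\alpha$ has class zero, and only the diagonal entries contribute. Let $f\colon G\to G'$ and $\beta\colon FG'\to GF'$. Conjugating the off-diagonal matrix $\beta$ on $G\oplus G'$ by $1+f$ gives
\begin{equation}\label{cyc}
[G,\beta f]=[G',f\beta].
\end{equation}
The same holds in $h\cS$. It also holds in $h\cR$, with $(G,W,a)$ in place of $G$ and $b$ in place of $\alpha$.

Define $\rho[G,\alpha]\colon\tr F\to\tr{F'}$ by sending $y\in F$ to the Hattori--Stallings trace of the right linear map $G\to GF'$, $g\mapsto\alpha(y\otimes g)$. This is an additive functor from $h\cT$ to vector spaces, and it extends the earlier $\rho$. On $h\cS$, the functors $\rho p_j$ form a short exact sequence. On $h\cR$ we have $\rho p_1=\rho p_2$: under $\tr{XY}=YX$, both are the partial trace over $W$ of $YXW\to WY'X'$.

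\begin{lemma}\label{plain}
The functor $\rho$ identifies the full subcategory of plain objects of $h\cC$ with the category of vector spaces if $\cC=\cT$ or $\cR$, and with the category of short exact sequences of vector spaces if $\cC=\cS$. Every object of $h\cC$ is a retract of a finite sum of plain objects.
\end{lemma}

\begin{proof}
Between plain objects of $h\cT$ or $h\cS$, the bimodule $G$ is a sum of copies of $k$. So every morphism is represented with $G=k$, and on such morphisms $\rho$ is the identity. In $h\cR$, first apply \eqref{cyc} to $(a,\mathrm{id})\colon(W,W,\mathrm{id})\to(G,W,a)$, and then argue in the same way.

Next take an object $(A,F_\bullet)$ of $\cS$, and a finite projective bimodule resolution $G_*\to A$. Each $F_\bullet G_i$ is a split exact sequence of projective bimodules, so it is projective in the exact category of short exact sequences. Both $F_\bullet G_*$ and $G_*F_\bullet$ resolve $F_\bullet$. Hence the identity lifts to a chain map $\alpha\colon F_\bullet G_*\to G_*F_\bullet$. It preserves the syzygies, so
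\[
\mathrm{id}=\sum_i(-1)^i[G_i,\alpha_i].
\]
Keeping diagonal entries, we need only factor a class $[Ae\otimes fA,\alpha]$ through a plain object. It factors through $(k,fF_\bullet f)$. The first factor is $Ae$ with the map $F_\bullet e\to Ae\otimes fF_\bullet f$, $y\mapsto\alpha(y\otimes f)$. The second is $fA$ with the multiplication map $fF_\bullet f\otimes fA\to fF_\bullet$. The same argument applies to $\cT$.

Finally take an object $(A,Ae,Y)$ of $\cR$. It maps to $(k,k,Ye)$ by $G=Ae$ and $W=k$, with $a$ and $b$ the identities. In the other direction take $G=eA$ and $W=k$, with $a(1)=e$ and $b$ the multiplication map. The composite has $G=Ae\otimes eA$. It is the identity, by \eqref{cyc} applied to the multiplication $f\colon Ae\otimes eA\to A$ and $\beta=\mathrm{id}_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shear}]
By Lemma \ref{plain} and \eqref{purity}, the functor $\iota$ induces an equivalence on $\Lo K$. So the homotopy (Z3) extends to a homotopy
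\[
H\colon\zeta\simeq\Phi\rho\quad\text{of maps }K(\cT)\to\bT.
\]
At an object $x$, the difference between $H$ and (Z1) is an element $\delta(x)\in\pi_1\bT$. It vanishes for plain $x$, by the choice of $H$. We show that it always vanishes.

On $\cS$, the diagrams defining the three maps $\sigma p_j$ form a short exact sequence. The additivity theorem gives a homotopy $\zeta p_2\simeq\zeta p_1+\zeta p_3$. A second such homotopy is obtained from $H$ and additivity for the $\rho p_j$. Their difference is a map $K(\cS)\to\Sigma^{-1}\bT$, and by \eqref{purity} it induces a homomorphism $K_0(h\cS)\to\pi_1\bT$.

At an object $x$, both additivity homotopies are the image under $\Phi$ of the path given by the exact sequence $\tr{F_\bullet}$. So the value of the homomorphism at $x$ is, up to sign,
\[
\delta(p_2x)-\delta(p_1x)-\delta(p_3x).
\]
This vanishes on plain objects, and they generate $K_0(h\cS)$ by Lemma \ref{plain}. Thus $\delta(A,F)$ is additive on exact sequences. Taking $F_1=0$ shows that it does not depend on the lattice.

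On $\cR$, the diagrams defining $\sigma p_1$ and $\sigma p_2$ have terms
\[
V_i=Y_iG_i\cdots G_{i-1}X_i,\qquad V_i'=Y_iX_iW_i\cdots W_{i-1}.
\]
Applying $a_i,\dots,a_{i-1}$ in turn gives maps $s_i\colon V_i'\to V_i$. These form a morphism of diagrams: both composites $V_i'\to V_{i+1}$ apply $a_i,\dots,a_{i-1}$ and $b_{i,t}$, move the new factor $W_i$ to the right, and apply $a_i$ again. This morphism is compatible with faces, degeneracies and rotation.

Choose any arrows going once round the cycle. The corresponding maps $b$ give a map $V_i\to V_i'$, whose two composites with $s_i$ are the composites of those arrows in $V$ and in $V'$. So the kernel and cokernel of $s$ are nilpotent, and $s$ is an isomorphism in $\Rep^b/\Nil$. This gives a homotopy $\zeta p_1\simeq\zeta p_2$, which on objects is induced by $\tr{XY}=YX$. Compare it with the homotopy obtained from $H$ and $\rho p_1=\rho p_2$. Arguing as for $\cS$, we find that $\delta(A,XY)=\delta(k,YX)=0$.

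So $\delta$ vanishes on each $Ae\otimes fA$. Every $F\in\mathbb B(A,A)$ has a finite resolution by sums of these, with syzygies in $\mathbb B(A,A)$. By additivity, $\delta=0$.

Now restrict $H$ to the path in $K(\cT)$ given by $g$. By (Z2), this is a homotopy from $\Phi\mu(g)$ to $\Phi\rho(g)$. Since $\delta=0$, it can be taken constant at both ends. Hence $\Phi(\theta(g))=0$.
\end{proof}

\section{The Cartan Determinant Theorem}

In this section we apply the Shearing Theorem to an algebra and to its opposite, and compare the results.

\begin{theorem}[The Cartan Determinant Theorem]\label{cartan}
Let $B$ be a finite-dimensional algebra of finite global dimension over an algebraically closed field of characteristic zero. Then $\det C_B=1$.
\end{theorem}

The map $\Phi$ need not be injective, so we first find classes that it detects. Keep the notation of Section 3. Let $\CC_2$ be the completed algebraic closure of $k$, and let $G_k$ be the absolute Galois group, regarded as a discrete group. By Suslin's theorem \cite{Suslin},
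\[
K(\cO_{\CC_2})^\wedge_2\simeq K(\CC_2)^\wedge_2\simeq ku^\wedge_2,
\]
with $\pi_2=\ZZ_2(1)=\ZZ_2\beta$. So $\Lo(K(\CC_2)^{BS^1})$ has homotopy only in even degrees, and its $\pi_2$ is
\[
\cM=\beta\,\ZZ_2[[q-1]]\subseteq\beta\,\QQ_2[[\beta t]],\qquad q=\exp(\beta t),
\]
where $t$ generates $H^2(BS^1)$. The group $G_k$ acts on $\beta$ by the cyclotomic character $\chi$, so it acts by $q\mapsto q^\chi$. Write $\cM=\ZZ_2(1)\oplus\cM_+$, where $\cM_+=(q-1)\cM$. The edge map for homotopy fixed points gives
\[
(\varepsilon_0,\varepsilon_+)\colon\pi_1\bigl(K(k)^{BS^1}\bigr)\to H^1(G_k,\ZZ_2(1))\oplus H^1(G_k,\cM_+).
\]
Here $\varepsilon_0$ is the Kummer class of the underlying element of $K_1(k)=k^\times$, and $\varepsilon_+$ vanishes on constants.

\begin{lemma}\label{detect}
The group $H^1(G_k,\cM_+)$ is torsion-free. If $\Phi(\theta)=0$ and $\varepsilon_+(\theta)=0$, then $\varepsilon_0(\theta)=0$.
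\end{lemma}

\begin{proof}
The field $\FF_2((q-1))$ is finite over $\FF_2((f))$ for every nonzero $f\in(q-1)\FF_2[[q-1]]$. The infinite group $\chi(G_k)$ acts on it faithfully and continuously, so it fixes no such $f$. Thus $H^0(G_k,\cM_+/2)=0$, which gives the first assertion.

Let $\CC_2^\flat$ be the tilt of $\CC_2$, and let $W$ denote Witt vectors. By \cite{Hesselholt,BMS}, the $2$-adic homotopy ring of $\TC^-(\cO_{\CC_2})$ is $W(\cO_{\CC_2}^\flat)[u,v]/(uv-\xi)$, with $|u|=2$ and $|v|=-2$. The class $\beta$ maps to a unit times $([\epsilon]-1)u$, where $\epsilon\ne1$ is a compatible system of $2$-power roots of unity. Inverting $\beta$ and completing gives
\[
\pi_*\Lo\TC^-(\cO_{\CC_2})=W(\CC_2^\flat)[\beta^{\pm1}].
\]
By naturality of the edge map, the hypotheses imply that $\varepsilon_0(\theta)$ maps to zero in $H^1(G_k,W(\CC_2^\flat)(1))$.

Let $\varphi$ be the Frobenius. In view of the exact sequence
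\[
0\to\ZZ_2(1)\to W(\CC_2^\flat)(1)\xrightarrow{\ \varphi-1\ }W(\CC_2^\flat)(1)\to0,
\]
it suffices to show that the middle term has no nonzero invariants. If it had one, there would be a unit $w\in W(\CC_2^\flat)$ on which $G_k$ acts by $\chi^{-1}$. Then $\varphi(w)/w$ lies in $W(\CC_2^\flat)^{G_k}=W(\FF)$, by the Ax--Sen--Tate theorem. So it equals $\varphi(z)/z$ for a unit $z\in W(\overline\FF)$, and $w\in\ZZ_2z$. This would make $\chi$ trivial on the inertia group, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cartan}]
We may assume that $B$ is given by a quiver with relations. The coefficients of the relations generate a finitely generated field, which embeds in a finite extension $k$ of $\QQ_2$. Extension of scalars preserves both the global dimension and the Cartan matrix of such an algebra. So we may assume that $B$ is an algebra in the sense of Section 3.

Let $S=ke_1\oplus\dots\oplus ke_n\subseteq B$ be spanned by the vertices, and write $C=(\dim e_iBe_j)$ for the Cartan matrix. Put
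\[
g=[{}_SB_B],\qquad g^*=[{}_BB_S].
\]
In $\pi_0\cK(S,S)={\rm M}_n(\ZZ)$ we have $gg^*=C$, which is invertible. A projective bimodule resolution of $B$ gives $1_B=g^*Dg$ for an integer matrix $D$. So $g$ and $g^*$ are isomorphisms.

Let $r$ be the involution of $K(k)^{BS^1}$ induced by inversion on $S^1$. Recall that the cyclic nerve of an opposite category is the original cyclic nerve with the circle reversed. We apply this to two symmetries.

The first symmetry regards an $A$-$A'$-bimodule as an $A'^\op$-$A^\op$-bimodule. It reverses composition and preserves $\tr-$. So $g^\op\colon B^\op\to S^\op$ is an isomorphism, and $\mu(g^\op)$ is the reverse of the path $r\mu(g)$. The map $\rho(g)$ sends $e_i$ to its class in $\tr B$. The map $\rho(g^\op)$ sends the class of $e_j$ to $\sum_i\dim(e_iBe_j)\,e_i$. Their composite is $C$, and therefore
\begin{equation}\label{opposite}
\theta(g^\op)+r\theta(g)=-[\det C],
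\end{equation}
where $[\det C]\in K_1(k)$ is regarded as a constant.

The second symmetry is duality. For an isomorphism $h$ in $\pi_0\cK$, put $m(h)=\varepsilon_+\theta(h)$. This is additive under composition, and it can be computed by closing up $\mu(h)$ with any path of constants. By Lemma \ref{mukai}, the definitions of $\tau$ and $m$ extend to the categories built from right projective bimodules and from left projective bimodules, both of which receive a functor from $\cK$.

The exact contravariant functor $G\mapsto G^*$ takes the first of these categories to the second. It reverses composition and sends $g$ to $g^*$. By Lemma \ref{mukai}, it intertwines the traces with the involution $d$ of $K(k)$ induced by vector space duality. Hence $m(g^*)=-rd\,m(g)$. Now $d$ is multiplicative and inverts $K_1$, so $d(\beta)=-\beta$. Also $r(t)=-t$. So $rd$ multiplies each $\beta^{i+1}t^i$ by $-1$, and it acts on $\cM$ by $-1$. It follows that
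\[
2m(g)=m(g)+m(g^*)=m(C).
\]
The restriction of $m$ to $\mathrm{GL}_n(\ZZ)$ is a homomorphism from a group with finite abelianization to a torsion-free group, by Lemma \ref{detect}. So $m(C)=0$, and then $m(g)=0$. By \eqref{opposite}, also $m(g^\op)=0$.

Theorem \ref{shear} and Lemma \ref{detect} now give $\varepsilon_0\theta(g)=\varepsilon_0\theta(g^\op)=0$. Since $r$ acts trivially on $\ZZ_2(1)$, equation \eqref{opposite} shows that the Kummer class of $\det C=\pm1$ vanishes. The Kummer class of $-1$ does not vanish, because $k$ has only finitely many roots of unity. Thus $\det C=1$.
\end{proof}

\section{The Classification Theorems}

We now assemble the results stated in the Introduction. Throughout, $k$ is any field of characteristic zero.

\begin{theorem}\label{invariance}
Let $E$ and $F$ be finite graphs without sinks. If $L_k(E)$ and $L_k(F)$ are Morita equivalent as $k$-algebras, then $\det(I-A_E)=\det(I-A_F)$.
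\end{theorem}

\begin{proof}
Extend scalars to the algebraic closure, and apply Theorems \ref{reduction} and \ref{cartan}.
\end{proof}

\begin{theorem}[The Morita Classification Theorem]\label{morita}
Let $E$ and $F$ be finite graphs such that $L_k(E)$ and $L_k(F)$ are purely infinite simple. Then conditions \emph{(F1)--(F4)} are equivalent.
\end{theorem}

\begin{proof}
Deleting sources changes neither the edge shift nor the invariants in (F2). So the equivalence of (F1) and (F2) is Franks's theorem \cite{Franks}. The equivalence of (F3) and (F4) is Stephenson's theorem, which holds for all unital rings; see \cite{ART}. That (F2) implies (F3) is proved in \cite{ALPS}.

Assume (F3). The graphs have no sinks, and both algebras have centre $k$ (see \cite{AAS}). The equivalence induces an isomorphism of centres, that is, an automorphism of $k$. Every automorphism of $k$ extends to $L_k(F)$ by acting on coefficients. After composing with such an automorphism, we may assume that the equivalence is $k$-linear. Now Theorem \ref{invariance} and the Morita invariance of $K_0$ give (F2).
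\end{proof}

\begin{theorem}[The Isomorphism Classification Theorem]\label{iso}
For $E$ and $F$ as in Theorem \ref{morita}, conditions \emph{(I1)} and \emph{(I2)} are equivalent.
\end{theorem}

\begin{proof}
An isomorphism preserves the pointed Grothendieck group, and it preserves the determinant by Theorem \ref{morita}. The converse is proved in \cite{ALPS}.
\end{proof}

\begin{example}
The algebras $L_2$ and $L_{2-}$ are the Leavitt path algebras of the graphs with adjacency matrices
\[
\begin{pmatrix}2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.
\]
Both are purely infinite simple with $K_0=0$, and the determinants $\det(I-A)$ are $-1$ and $1$. By Theorem \ref{morita} they are not Morita equivalent, and in particular not isomorphic, over any field of characteristic zero. Their graph $C^*$-algebras are isomorphic \cite{Rordam}. So isomorphism of graph $C^*$-algebras does not imply Morita equivalence of the complex Leavitt path algebras, even for unital simple algebras.
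\end{example}

\end{document}
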